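# Every separable Banach space can be renormed to have the fixed point property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every separable Banach space has an equivalent norm for which every nonexpansive self-map of a nonempty closed bounded convex set has a fixed point. In particular, $c_0$, $L_1[0,1]$ and $C[0,1]$ have such norms. Separability cannot be omitted.

## 1. Introduction

A Banach space has the *fixed point property* (FPP) if every nonexpansive self-map of a nonempty closed bounded convex subset has a fixed point. It has the *weak FPP* if this holds for weakly compact convex sets, and the *ball fixed point property* (BFPP) if it holds for the closed unit ball.

Avilés, Japón, Lennard, Martínez-Cervantes and Stawski [1] asked which real spaces $C(K)$ have the BFPP. They showed that it fails for every infinite metrizable $K$. Barroso [2] then proved that it holds exactly when $K$ is extremally disconnected, and DiPaulo [5] settled the locally compact case. These results concern the supremum norm. We address the underlying isomorphic question: can the linear-topological structure of a separable space force the existence of a fixed point free nonexpansive map?

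The best previous results are as follows.

* Every separable space has an equivalent norm with normal structure (Zizler [13]), and hence with the weak FPP (Kirk [10]). A recent preprint [14] shows that every equivalent norm on $c_0$ has the weak FPP.
* Every reflexive space can be renormed to have the FPP (Domínguez Benavides [6]). OpenAI has announced that no renorming is needed; see the account in [15].
* Lin [11] renormed $\ell_1$ to have the FPP, giving the first nonreflexive example. His method was extended in [9] and, most recently, by Domínguez Benavides, Japón and Lin [7]. Their criterion covers nonreflexive variable Lebesgue spaces and assumes a boundedly complete scheme of projections.
* The spaces $\ell_\infty$, $\ell_1(\Gamma)$ and $c_0(\Gamma)$, for uncountable $\Gamma$, fail the FPP under every equivalent norm (Dowling, Lennard and Turett; see [8]).

To our knowledge, the renorming problem has remained open for each of $c_0$, $L_1[0,1]$ and $C[0,1]$. We solve it for all separable spaces.

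**Theorem.** *Every separable real or complex Banach space has an equivalent norm with the fixed point property.*

Thus a space with the FPP can be isomorphic to $c_0$, or can contain an isomorphic copy of every separable space. For spaces of continuous functions we obtain the following.

**Corollary.** *If $K$ is compact and metrizable, then $C(K)$ has an equivalent norm with the FPP, and hence with the BFPP. If $K$ is an Eberlein compact, the real space $C(K)$ has an equivalent norm with the FPP if and only if $K$ is metrizable.*

Indeed, a nonmetrizable Eberlein compact contains uncountably many disjoint nonempty open sets [12]. Then $C(K)$ contains $c_0(\omega_1)$, and [8] applies.

**Outline.** We work in a space with a basis and construct the norm in Section 2. In Sections 3 and 4 we extend a nonexpansive map to the bidual. There we find a point whose coordinate sequence $\xi$ is preserved by the map, and whose distance to the space is controlled by the oscillation of $\xi$ at infinity. If that oscillation is zero, the point is a fixed point in the original set. If it is positive, Section 5 shows that the norm is rigid enough to force the map to fix any prescribed point.

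The weights $\gamma_k$ below are Lin's device [11]. Lemma 6 is a normal structure argument in the style of Kirk [10]. Lemma 7 uses a compact semigroup of nonexpansive maps, as in Bruck [4]. The function $\Psi$ is in the spirit of renormings with only trivial isometries [3]. The proof of the theorem itself relies only on standard functional analysis.

## 2. The norm

The FPP passes to closed subspaces, and every separable space embeds in $C[0,1]$, which has a Schauder basis. So it suffices to treat a space $X$ with a basis. After a first renorming, we may assume that the basis is normalized and bimonotone. That is, $\|Ex\|\le\|x\|$ for every interval $E\subset\mathbb N$, where $Ex$ is the restriction of the coordinate sequence of $x$ to $E$. Let $P_k$ be the projection onto the first $k$ coordinates and let $Q_k=I-P_k$, for $k\ge0$.

Let $Y\supset X$ be the space of scalar sequences $u$ with $\|u\|:=\sup_k\|P_ku\|<\infty$. We write $\rightharpoonup$ for **coordinatewise** convergence. Closed balls of $Y$ are compact and metrizable in the coordinatewise topology. Put
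$$
e(u)=\lim_k\|Q_ku\|,\qquad \Sigma_M(u)=\sup\sum_{i=1}^M\|E_iu\|,
$$
where the supremum is over pairwise disjoint finite intervals $E_1,\dots,E_M$. The seminorm $e$ has kernel $X$. For every interval $E$,
$$
\max\{\|u\|,Me(u)\}\le\Sigma_M(u)\le M\|u\|,\qquad \Sigma_M(Eu)\le\Sigma_M(u).
$$
Cutting $M$ disjoint intervals at $k$ produces at most $M+1$ pieces, so
$$
\Sigma_M(u)\le(M+1)\max\{\|P_ku\|,\|Q_ku\|\}.\tag{1}
$$

Fix the constants
$$
\kappa=10^{-3},\qquad\Lambda=10^4,\qquad L=10^5,
$$
and define
$$
A(u)=\sup_{M\ge1}\frac{\Sigma_M(u)}{M+\Lambda}.
$$
This is a coordinatewise lower semicontinuous norm on $Y$, and
$$
\max\{e(u),\|u\|/(\Lambda+1)\}\le A(u)\le\|u\|.\tag{2}
$$

Let $\mathcal F\subset Y^*$ be the linear span of the coordinate functionals. Choose a dense sequence $(f_k)_{k\ge1}$ in its unit ball and put $a_k=4^{-k^2}$. For $t\ge0$ and $u\in Y$ define
$$
\Psi(t,u)=t+\sum_k a_k\big(|f_k(u)|-a_kt\big)_+
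=\Big(1-\sum_ka_k^2\Big)t+\sum_ka_k\max\{a_kt,|f_k(u)|\}.
$$
The function $\Psi$ is subadditive, positively homogeneous and nondecreasing in $t$. It is continuous on bounded sets when $Y$ has the coordinatewise topology. Also $t\le\Psi(t,u)\le t+\|u\|$.

**Lemma 1.** *Let $t>0$ and $u\in Y$.*

(a) *If $u\ne0$, then $\Psi(t,u)>t$.*

(b) *$\Psi(t,hu)=t+o(h)$ as $h\downarrow0$.*

(c) *Suppose that $w_h\to w$ in norm as $h\downarrow0$, and that $\Psi(t,hw_h)\le\Psi(t,hu)$ for all small $h>0$. Then $w=\mu u$ for a scalar $\mu$ with $|\mu|\le1$.*

*Proof.* By homogeneity, assume $t=1$. Every element of the unit ball of $\mathcal F$ is the limit of a subsequence of $(f_k)$, which gives (a). Dominated convergence gives (b).

For (c), put $h_k=2^ka_k$. We claim that
$$
\frac{\Psi(1,h_kv)-1}{a_kh_k}-|f_k(v)|\longrightarrow0
$$
uniformly for $v$ in a bounded set. Since $h_k/a_{k-1}\to0$, the terms of the series with index less than $k$ eventually vanish. The $k$th term contributes $(|f_k(v)|-2^{-k})_+$ to the quotient. The remaining terms contribute at most $\|v\|\sum_{j>k}a_j/a_k$, which tends to $0$. This proves the claim.

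It follows that $|f_k(w)|\le|f_k(u)|+o(1)$. Hence $|f(w)|\le|f(u)|$ for every $f\in\mathcal F$. Since $\mathcal F$ separates points, (c) follows. ∎

Define
$$
W(u)=L\,\Psi(A(u),u).
$$
This is a coordinatewise lower semicontinuous norm on $Y$, with
$$
4\|u\|\le W(u)\le2L\|u\|.\tag{3}
$$
Let $G=\{g\in\mathcal F:|g|\le W\}$. It is convex and contains the unit ball of $\mathcal F$. By the Hahn–Banach theorem, $W(u)=\sup_{g\in G}|g(u)|$. Choose a norm dense sequence $(g_j)_{j\ge1}$ in $G$ and put
$$
\Phi(t,u)=\Big(\sum_j2^{-j}\max\{t,|g_j(u)|\}^2\Big)^{1/2}.
$$
Like $\Psi$, the function $\Phi$ is subadditive, positively homogeneous, nondecreasing in $t$, and coordinatewise continuous on bounded sets. Moreover,
$$
t\le\Phi(t,u)\le\max\{t,W(u)\},\qquad \Phi(t,u)=t\iff W(u)\le t.\tag{4}
$$

Finally, let $\gamma_k=1-2^{-k}/100$ and $|u|_2=(\sum_i2^{-i}|u_i|^2)^{1/2}\le\|u\|$. For $x\in X$ set
$$
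V(x)=\sup_{k\ge0}\gamma_k\Sigma_3(Q_kx),\qquad
B(x)=\kappa\big(V(x)^2+|x|_2^2\big)^{1/2},\qquad
p(x)=\max\{A(x),B(x)\},
$$
and
$$
\boxed{N(x)=\Phi(p(x),x).}
$$
For every $k$ we have
$$
\gamma_k\Sigma_3(Q_kx)\le V(x)\le\max\{\gamma_k\Sigma_3(x),\Sigma_3(Q_kx)\}.\tag{5}
$$
Also
$$
\tfrac\kappa2\|x\|\le0.99\,\kappa\,\Sigma_3(x)\le p(x)\le N(x)\le2L\|x\|.\tag{6}
$$
Thus $N$ is an equivalent norm on $X$. We shall prove that $(X,N)$ has the FPP.

## 3. Estimates in the bidual

**Lemma 2.** *There is a net of linear maps $\pi_\alpha:X^{**}\to X$ such that $\operatorname{dist}(\pi_\alpha\zeta,D)\to0$ whenever $D\subset X$ is convex and $\zeta\in\overline D^{w^*}$.*

*Proof.* Take finitely many such pairs $(\zeta_j,D_j)$, $j\le n$. The vectors $(\pi\zeta_j-d_j)_{j\le n}$, with $\pi:X^{**}\to X$ linear and $d_j\in D_j$, form a convex subset of $X^n$. Given finitely many $x^*\in X^*$, there is a linear $\pi$ with $x^*(\pi\zeta)=\zeta(x^*)$ for these $x^*$ and all $\zeta$. Hence $0$ lies in the weak closure of this convex set, and therefore in its norm closure. Index the net by finite families of pairs and positive tolerances. ∎

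Pass to a universal subnet, so that limits in compact spaces exist along $\alpha$. For nets, "bounded" will mean eventually bounded. Applying Lemma 2 to balls, half-spaces and singletons shows that $(\pi_\alpha\zeta)$ is bounded, converges weak\* to $\zeta$, and converges in norm if $\zeta\in X$.

If $\varphi$ is a convex Lipschitz function on $X$, then
$$
\zeta\longmapsto\lim_\alpha\varphi(\pi_\alpha\zeta)\tag{7}
$$
is a convex extension of $\varphi$ to $X^{**}$. It is weak\* lower semicontinuous, because its sublevel set at height $c$ is $\bigcap_{c'>c}\overline{\{\varphi\le c'\}}^{w^*}$. We extend $\|\cdot\|,\Sigma_M,A,V,B,p,N$ to $X^{**}$ by (7), keeping their names. All the extensions are norms, and the first is the usual bidual norm.

For $\zeta\in X^{**}$, let $\hat\zeta\in Y$ be the sequence of its values on the coordinate functionals. Put
$$
P_k\zeta=P_k\hat\zeta\in X,\qquad Q_k\zeta=\zeta-P_k\zeta,\qquad s(\zeta)=\lim_k\|Q_k\zeta\|.
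$$
The seminorm $s$ has kernel $X$, and
$$
\|\hat\zeta\|\le\|\zeta\|,\qquad e(\hat\zeta)\le s(\zeta)\le\|\zeta\|\le\|\hat\zeta\|+s(\zeta).\tag{8}
$$
Since $\|\pi_\alpha Q_k\zeta-Q_k\pi_\alpha\zeta\|\to0$, inequalities (5) and (6) hold on $X^{**}$. Passing to the limit also gives $p=\max\{A,B\}$ on $X^{**}$, and
$$
B(\zeta)^2=\kappa^2\big(V(\zeta)^2+|\hat\zeta|_2^2\big),\qquad N(\zeta)=\Phi(p(\zeta),\hat\zeta).
$$

**Lemma 3.** *Let $(v_i)$ denote a bounded net in $X^{**}$.*

(a) *If $\hat v_i\rightharpoonup u$, then $\limsup N(v_i)\le\max\{\limsup p(v_i),W(u)\}$.*

(b) *If $\hat v_i\rightharpoonup0$, then $N(v_i)-\max\{A(v_i),\kappa\Sigma_3(v_i)\}\to0$.*

(c) *Given $k$ and $b,d_0>0$, there is $\sigma_0\in(0,1)$, depending only on these numbers, with the following property. Suppose that $d\ge d_0$, $0<\sigma\le\sigma_0$, $w_i\in X^{**}$, and*
$$
\hat v_i\rightharpoonup0,\quad\limsup\Sigma_3(v_i)\le d,\quad\|w_i\|\le b,\quad\limsup\Sigma_3(Q_kw_i)\le0.9\,d.
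$$
*Then $\limsup B((1-\sigma)v_i+\sigma w_i)\le(1-\sigma/20)\kappa d$.*

*Proof.* Part (a) follows from (4) and the continuity of $\Phi$. In (b), we have $0\le N(v_i)-p(v_i)\le\Phi(0,\hat v_i)\to0$ and $|\hat v_i|_2\to0$. Also $V(v_i)-\Sigma_3(v_i)\to0$ by (5), since $P_kv_i\to0$ for every $k$.

For (c), put $z_i=(1-\sigma)v_i+\sigma w_i$. By (5),
$$
\limsup V(z_i)\le d\max\{\gamma_k(1+3\sigma b/d_0),\,1-\sigma/10\},
$$
and $\limsup|\hat z_i|_2\le\sigma b$. For small $\sigma$, the maximum equals $1-\sigma/10$, and $(1-\sigma/10)^2+(\sigma b/d_0)^2\le(1-\sigma/20)^2$. ∎

For $\zeta\in X^{**}$, let $Z_n(\zeta)$ be the set of $y\in X$ for which there is $S\in\operatorname{conv}\{P_k:k\ge n\}$ with
$$
\Sigma_M(y-S\hat\zeta)\le s(\zeta)+M/n\qquad\text{for all }M.\tag{9}
$$
These sets are convex and decrease with $n$.

**Lemma 4.** *If $y_\alpha\in X$ and $\|y_\alpha-\pi_\alpha\zeta\|\to0$, then for each $n$ we eventually have $y_\alpha\in Z_n(\zeta)$.*

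*Proof.* The set $Z_n(\zeta)$ contains every point at distance less than $\frac1n-\frac1{n+1}$ from $Z_{n+1}(\zeta)$. By Lemma 2, it therefore suffices to prove that $\zeta\in\overline{Z_n(\zeta)}^{w^*}$ for every $n$.

Let $O$ be a convex weak\* neighbourhood of $\zeta$, let $\varepsilon>0$, and write $s=s(\zeta)$. Choose $k_1\ge n$ with $\|Q_{k_1}\zeta\|<s+\varepsilon$. Inductively choose $x_i\in O$ from the net $(\pi_\alpha\zeta)$, and then $k_{i+1}>k_i$, so that
$$
\|Q_{k_1}x_i\|<s+\varepsilon,\qquad\|P_{k_i}(x_i-\hat\zeta)\|<\varepsilon,\qquad\|Q_{k_{i+1}}x_i\|<\varepsilon.
$$
The successive blocks $b_i=(P_{k_{i+1}}-P_{k_i})x_i$ satisfy $\|b_i\|<s+\varepsilon$ and $\|x_i-P_{k_i}\hat\zeta-b_i\|<2\varepsilon$.

A family of $M$ disjoint intervals and a family of $J$ disjoint intervals have at most $M+J$ nonempty pairwise intersections. Hence $\Sigma_M(b_1+\dots+b_J)\le(M+J)(s+\varepsilon)$. With $y=J^{-1}\sum_{i\le J}x_i\in O$ and $S=J^{-1}\sum_{i\le J}P_{k_i}$, we get
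$$
\Sigma_M(y-S\hat\zeta)\le(1+M/J)(s+\varepsilon)+2M\varepsilon\qquad\text{for all }M.
$$
For small $\varepsilon$ and large $J$, this gives (9). ∎

**Lemma 5.** (a) *For $\eta\in X^{**}$,*
$$
\Sigma_3(\eta)\le s(\eta)+3\|\hat\eta\|,\qquad A(\eta)\le\max\{\|\hat\eta\|,s(\eta)/\Lambda\}.
$$

(b) *Let $H\subset X^{**}$ be a nonempty bounded set whose elements all have the same coordinate sequence $\xi$. For $\zeta\in X^{**}$ put*
$$
s_H=\sup_{\eta\in H}s(\eta),\qquad d_H(\zeta)=\lim_\alpha\sup_{\eta\in H}\Sigma_3(\eta-\pi_\alpha\zeta),\qquad m=\max\{\|\xi-\hat\zeta\|,e(\xi)\}.
$$
*Then*
$$
\lim_\alpha\sup_{\eta\in H}A(\eta-\pi_\alpha\zeta)\le\max\Big\{m,\frac{s_H+s(\zeta)}{\Lambda-1}\Big\},\tag{10}
$$
$$
\|\xi-\hat\zeta\|+s_H+s(\zeta)-e(\xi)\le d_H(\zeta)\le s_H+s(\zeta)+4m.\tag{11}
$$

*Proof.* By Lemma 4, for each $j$ we eventually have
$$
\Sigma_M(\pi_\alpha\eta)\le s(\eta)+\Sigma_M(\hat\eta)+M/j\qquad\text{for all }M.\tag{12}
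$$
This proves (a).

For (b), let $y\in Z_n(\zeta)$ and put $m_n=\max\{\|\xi-\hat\zeta\|,\|Q_n\xi\|\}+1/n$. Since $\xi-P_k\hat\zeta=P_k(\xi-\hat\zeta)+Q_k\xi$, inequalities (1) and (9) give
$$
\Sigma_M(\xi-y)\le s(\zeta)+(M+1)m_n.
$$
Apply (12) to $\eta-y$, where $\eta\in H$. Using $M+\Lambda=(M+1)+(\Lambda-1)$, we obtain
$$
\Sigma_3(\eta-y)\le s_H+s(\zeta)+4m_n,\qquad A(\eta-y)\le\max\Big\{m_n,\frac{s_H+s(\zeta)}{\Lambda-1}\Big\}.
$$
Lemma 4 and $m_n\to m$ now give (10) and the upper bound in (11).

For the lower bound, note that for $k<k'$ the inequality
$$
\Sigma_3(x)\ge\|P_kx\|+\|(P_{k'}-P_k)x\|+\|Q_{k'}x\|
$$
holds on $X$, and hence on $X^{**}$. Apply it to $\eta-y$, with $\eta\in H$ and $y\in X$, and let $k'\to\infty$. This gives
$$
\Sigma_3(\eta-y)\ge\|P_k(\xi-y)\|+\|Q_ky\|-\|Q_k\xi\|+s(\eta).
$$
Take the supremum over $\eta$, put $y=\pi_\alpha\zeta$, and pass to the limit in $\alpha$ and then in $k$. ∎

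## 4. Minimal sets in the bidual

From now on, $C\subset X$ is nonempty, closed, bounded and convex, and $T:C\to C$ is $N$-nonexpansive. By translation we assume $0\in C$.

Let $\Omega=\overline C^{w^*}\subset X^{**}$, so that $\Omega\cap X=C$. For $\zeta\in\Omega$, use Lemma 2 to choose $c_\alpha(\zeta)\in C$ with $\|c_\alpha(\zeta)-\pi_\alpha\zeta\|\to0$. Define
$$
F\zeta=w^*\text{-}\lim_\alpha Tc_\alpha(\zeta).
$$
Then $F:\Omega\to\Omega$ extends $T$. By weak\* lower semicontinuity,
$$
N(F\zeta-F\eta)\le\lim_\alpha N(\pi_\alpha\zeta-\pi_\alpha\eta)=N(\zeta-\eta).
$$

An *invariant set* will mean a nonempty weak\* compact convex set $H\subset\Omega$ with $F(H)\subset H$. By Zorn's lemma, every invariant set contains a minimal one.

A *Lyapunov function* is a convex weak\* lower semicontinuous function $\varphi:\Omega\to\mathbb R$ with $\varphi\circ F\le\varphi$. Its nonempty sublevel sets are invariant, so it is constant on each minimal set.

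For a minimal set $H$, put
$$
\rho_H(\zeta)=\sup_{\eta\in H}N(\eta-\zeta),\qquad\varphi_H(\zeta)=\lim_\alpha\rho_H(\pi_\alpha\zeta).
$$
Minimality gives $H=\overline{\operatorname{conv}}^{w^*}F(H)$, so $\rho_H$ is a Lyapunov function. So is $\varphi_H$: it is of the form (7), and
$$
\varphi_H(F\zeta)\le\lim_\alpha\rho_H(Tc_\alpha(\zeta))\le\lim_\alpha\rho_H(c_\alpha(\zeta))=\varphi_H(\zeta).
$$

**Lemma 6.** *All elements of a minimal set $H$ have the same coordinate sequence.*

*Proof.* Let $D$ be the $N$-diameter of $H$. Since $\rho_H$ is constant on $H$, it equals $D$ there. Suppose that $\eta,\eta'\in H$ and $\hat\eta\ne\hat\eta'$, and let $\eta''=(\eta+\eta')/2$. Choose $\omega_n\in H$ with $N(\omega_n-\eta'')\to D$. After passing to a subsequence,
$$
\hat\omega_n-\hat\eta\rightharpoonup u,\qquad\hat\omega_n-\hat\eta'\rightharpoonup u',
$$
and $p(\omega_n-\eta)$, $p(\omega_n-\eta')$, $p(\omega_n-\eta'')$ converge to $t,t',t''$ respectively. Put $u''=(u+u')/2$. Then
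$$
t''\le(t+t')/2,\qquad\Phi(t,u)\le D,\qquad\Phi(t',u')\le D,\qquad\Phi(t'',u'')=D.
$$
Apply strict convexity of the square to each term of $\Phi^2$, and then use the density of $(g_j)$. We obtain
$$
\max\{t,|g(u)|\}=\max\{t',|g(u')|\}=\max\{t'',|g(u'')|\}\qquad(g\in G).
$$
Taking $g=0$ shows that $t=t'=t''$.

If $|g(u)|>t$ for some $g\in G$, then $|g(u)|=|g(u')|=|g(u'')|$, so $g(u)=g(u')$. The same applies to $(1-\varepsilon)g+\varepsilon f$ for small $\varepsilon>0$ and every $f$ in the unit ball of $\mathcal F$. This would give $u=u'$, which is false. Hence $W(u)\le t$, and likewise $W(u')\le t$. By (4), $t=D$. By (3),
$$
\|\hat\eta-\hat\eta'\|=\|u-u'\|\le D/2.
$$

This last bound therefore holds for every pair of elements of $H$. Lemma 5(a) and (6) give
$$
A(\omega_n-\eta'')\le\max\{D/2,\,2D/(\kappa\Lambda)\}=D/2.
$$
Since $p(\omega_n-\eta'')\to D>0$, it follows that $B(\omega_n-\eta'')\to D$. But convexity of $V^2$ and the parallelogram law give
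$$
B(\omega_n-\eta'')^2\le D^2-\tfrac14\kappa^2|\hat\eta-\hat\eta'|_2^2,
$$
a contradiction. ∎

Write $\xi_H$ for this common coordinate sequence and $e_H=e(\xi_H)$. Lemma 5(b) now applies to every minimal set.

**Lemma 7.** *Let $z\in C$ and $0<\sigma<1$. There is a point $\zeta$ in some minimal set such that every Lyapunov function $\varphi$ satisfies*
$$
\varphi(\zeta)\le\varphi((1-\sigma)\zeta+\sigma z)\qquad\text{and}\qquad\varphi(\zeta)\le\varphi(z).
$$

*Proof.* Let $\mathcal S$ be the set of $N$-nonexpansive maps $\Omega\to\Omega$ that map every invariant set into itself. It is a convex semigroup containing $F$ and the identity. It is compact for pointwise weak\* convergence, and $R'\mapsto R'\circ R$ is continuous for each $R$.

By Zorn's lemma there is a minimal nonempty closed set $\mathcal I\subset\mathcal S$ with $\mathcal S\circ\mathcal I\subset\mathcal I$. Then $\mathcal S\circ R=\mathcal I$ for every $R\in\mathcal I$. For $\omega\in\Omega$, the set $\mathcal I\omega=\mathcal S(R\omega)$ is therefore invariant. It is minimal: if an invariant subset contains $R'\omega$, with $R'\in\mathcal I$, then it contains $\mathcal S(R'\omega)=\mathcal I\omega$.

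Fix $R\in\mathcal I$. By the contraction principle there is $\zeta\in\Omega$ with
$$
\zeta=R((1-\sigma)\zeta+\sigma z).
$$
This point belongs to a minimal set. Since $R$ preserves the sublevel sets of every Lyapunov function, the first inequality holds. The second follows from the first by convexity. ∎

**Proposition 8.** *There are a minimal set $H$ and $\zeta\in H$ with $\kappa\,d_H(\zeta)\le e_H$.*

*Proof.* Suppose that $e_H<\kappa d_H(\zeta)$ for every minimal $H$ and every $\zeta\in H$.

*Step 1: the value of $\varphi_H$ on $H$.* For $\zeta\in H$, (11) reads
$$
s_H+s(\zeta)-e_H\le d_H(\zeta)\le s_H+s(\zeta)+4e_H.\tag{13}
$$
Since $e_H\le s(\zeta)\le s_H$, we have $s_H\le d_H(\zeta)\le6s_H$. Consequently $e_H<0.006\,s_H$. In particular $s_H>0$, and
$$
\max\{e_H,\,2s_H/(\Lambda-1)\}<\kappa d_H(\zeta).\tag{14}
$$
By Lemma 3(b), (10) and (14), $\varphi_H(\zeta)=\kappa d_H(\zeta)$. Since $\varphi_H$ is constant on $H$, so is $d_H(\cdot)$. Denote its value on $H$ by $d_H$. Then (13) gives
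$$
1.99\,s_H\le d_H\le2.03\,s_H.
$$

Put
$$
\Omega_H=\{\omega\in\Omega:\varphi_H(\omega)\le2.05\,\kappa s_H\}.
$$
This invariant set meets $C$, because it eventually contains $c_\alpha(\zeta)$ for $\zeta\in H$. By (6), $\varphi_H(\omega)\ge0.99\,\kappa d_H(\omega)$ for every $\omega\in\Omega$. The lower bound in (11) therefore gives
$$
\|\xi_H-\xi_{H'}\|+s_{H'}\le1.1\,s_H\qquad\text{for every minimal }H'\subset\Omega_H.\tag{15}
$$

*Step 2: localization.* We claim that there is a minimal $H$ such that
$$
s_{H'}\ge0.9\,s_H\qquad\text{for every minimal }H'\subset\Omega_H.\tag{16}
$$
Otherwise there are minimal sets with $H_{i+1}\subset\Omega_{H_i}$ and $s_{H_{i+1}}<0.9\,s_{H_i}$. Choose $\zeta_i\in H_i$. By (8) and (15),
$$
\|\zeta_{i+1}-\zeta_i\|\le3s_{H_i},\qquad\|F\zeta_i-\zeta_i\|\le2s_{H_i}.
$$
Thus $\zeta_i$ converges in norm to a fixed point of $F$ at which $s$ vanishes. This point forms a minimal set, contradicting the positivity of $s_H$ in Step 1.

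Fix $H$ as in (16). Choose $z\in C\cap\Omega_H$ and $k$ with $\|Q_k(\xi_H-z)\|\le0.01\,s_H$. For every minimal $H'\subset\Omega_H$, (15) and (16) give $\|\xi_H-\xi_{H'}\|\le0.2\,s_H$. We also have $d_{H'}\ge1.99\,s_{H'}\ge s_H$. By Lemma 5(a),
$$
\Sigma_3(Q_k(\eta-z))\le s_{H'}+0.63\,s_H\le1.7\,s_{H'}\le0.9\,d_{H'}\qquad(\eta\in H').\tag{17}
$$
Note that $k$ does not depend on $H'$.

*Step 3: moving towards $z$.* Let $b>0$ bound the $\|\cdot\|$-diameter of $\Omega$. Take $\sigma>0$ small enough for Lemma 3(c), with these $k,b$ and $d_0=s_H$, and so small that $2L\sigma b<\kappa s_H$.

Let $\zeta$ be given by Lemma 7, and let $H'$ be the minimal set containing it. Since $\varphi_H(\zeta)\le\varphi_H(z)$, we have $H'\subset\Omega_H$. Put $\zeta'=(1-\sigma)\zeta+\sigma z$. For arbitrary $\eta_\alpha\in H'$, consider
$$
v_\alpha=\eta_\alpha-\pi_\alpha\zeta'=(1-\sigma)(\eta_\alpha-\pi_\alpha\zeta)+\sigma(\eta_\alpha-z)+o(1).
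$$
Lemma 3(c) and (17) give
$$
\lim B(v_\alpha)\le(1-\sigma/20)\kappa d_{H'}.
$$
By (10),
$$
\lim A(v_\alpha)\le\max\{\sigma b,\ e_{H'},\ 2s_{H'}/(\Lambda-1)\}.
$$
Finally, $\hat v_\alpha\rightharpoonup\sigma(\xi_{H'}-z)$, and the $W$-norm of this limit is at most $2L\sigma b$.

These three bounds do not depend on the choice of $(\eta_\alpha)$. By (14) and the choice of $\sigma$, each is strictly less than $\kappa d_{H'}$. Lemma 3(a) yields
$$
\varphi_{H'}(\zeta')<\kappa d_{H'}=\varphi_{H'}(\zeta),
$$
contradicting Lemma 7. ∎

## 5. Rigidity

Take $H$ and $\zeta$ from Proposition 8, and put
$$
\xi=\hat\zeta=\widehat{F\zeta},\qquad r=e(\xi),\qquad s=s(\zeta).
$$
Then $\lim_\alpha\Sigma_3(\zeta-\pi_\alpha\zeta)\le r/\kappa$, and (11) gives $2s\le1001r$.

If $r=0$, then $s=0$, so $\zeta\in C$. The points $\zeta$ and $T\zeta$ have the same coordinates, and we have found a fixed point.

**Assume from now on that $r>0$. We shall prove that $T0=0$.**

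Using Lemma 4, choose $y_n\in C$ inductively from the net $(c_\alpha(\zeta))$ so that
$$
y_n\in Z_n(\zeta),\qquad\|P_n(y_n-\xi)\|<1/n,\qquad\|P_n(Ty_n-\xi)\|<1/n,
$$
$$
\Sigma_3(\zeta-y_n)<r/\kappa+1/n,\qquad\Sigma_3(y_n-y_l)<r/\kappa+1/l\quad(l<n).
$$
The last condition can be met because $\Sigma_3(c_\alpha(\zeta)-y_l)\to\Sigma_3(\zeta-y_l)$.

Let $C_n=\operatorname{conv}\{y_i:i\ge n\}$. Then $C_n\subset C\cap Z_n(\zeta)$, and the $\Sigma_3$-diameter of $C_n$ is at most $r/\kappa+1/n$. Every sequence $x_n\in C_n$ satisfies $x_n\rightharpoonup\xi$.

### 5.1. Flat directions of the norm

**Lemma 9.** *There is $\sigma_0\in(0,1)$ such that the following hold.*

(a) *If $v\in X$ and $0\le\beta\le\theta$, then*
$$
\lim_n\sup_{x,x'\in C_n}A\big(v+\theta x-(\theta-\beta)x'\big)\le\max\{\|v+\beta\xi\|,\theta r\}.
$$

(b) *If $0<\sigma\le\sigma_0$, then $B(x-(1-\sigma)x')<r$ for all $x,x'\in C_n$, once $n$ is large enough.*

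(c) *If $0\le\beta\le\sigma_0\theta$, then*
$$
\lim_n\sup_{x,x'\in C_n}N\big(\theta x-(\theta-\beta)x'\big)\le\theta r.
$$

*Proof.* (a) Let $S,S'$ correspond to $x,x'$ in (9), and put
$$
u=v+\beta S\xi+(\theta-\beta)(S-S')\xi.
$$
The vector $(S-S')\xi$ is a convex combination of vectors $\pm E\xi$, where $E$ is an interval beyond $n$. Hence
$$
P_nu=P_n(v+\beta\xi),\qquad\|Q_nu\|\le\|Q_nv\|+\theta\|Q_n\xi\|.
$$
By (1) and (9), for every $M$,
$$
\Sigma_M\big(v+\theta x-(\theta-\beta)x'\big)\le2\theta(s+M/n)+(M+1)\max\{\|v+\beta\xi\|,\ \|Q_nv\|+\theta\|Q_n\xi\|\}.
$$
Divide by $M+\Lambda$ and use $2s\le(\Lambda-1)r$.

(b) Choose $k$ with $\|Q_k\xi\|\le2r$. For $x\in C_n$, (9) gives $\Sigma_3(Q_kx)\le s+3/n+6r$, which is less than $0.9\,r/\kappa$ for large $n$. Apply Lemma 3(c), with $d=d_0=r/\kappa$, to
$$
x_n-(1-\sigma)x_n'=(1-\sigma)(x_n-x_n')+\sigma x_n,
$$
where $x_n,x_n'\in C_n$ are arbitrary. This supplies $\sigma_0$. Decrease it so that $\sigma_0W(\xi)\le r$.

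(c) We have $\|\beta\xi\|\le W(\beta\xi)\le\theta r$. If $\beta>0$, combine (a), (b) and Lemma 3(a). If $\beta=0$, combine (a), the bound on the $\Sigma_3$-diameter of $C_n$, and Lemma 3(b). ∎

Fix a free ultrafilter on $\mathbb N$. From here on, all limits in $l,n,m$ are taken along it, and limits of vectors are coordinatewise. Given a sequence $x_n\in C_n$ and $\delta\in\mathbb R^3$, put
$$
x_{lnm}(\delta)=\delta_1x_l+\delta_2(x_n-x_l)+\delta_3(x_m-x_n)\qquad(l<n<m).
$$
Define the closed convex cone
$$
\mathcal D=\{\delta\in\mathbb R^3:\ 0\le\delta_1\le\sigma_0\delta_2,\quad L\Psi(\delta_2r,\delta_1\xi)\le\delta_3r\}.
$$
Its elements satisfy $0\le\delta_1\le\delta_2\le\delta_3$. Its interior is the nonempty set where all three defining inequalities are strict.

**Lemma 10.** *If $\delta\in\operatorname{int}\mathcal D$, then for every sufficiently large $l$,*
$$
\lim_n\lim_mN(x_{lnm}(\delta))\le\delta_3r.
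$$

*Proof.* We have
$$
x_{lnm}(\delta)=\delta_3x_m-(\delta_3-\delta_2)x_n-(\delta_2-\delta_1)x_l.
$$
Its limit in $m$ and then $n$ is $w_l=\delta_2\xi-(\delta_2-\delta_1)x_l$, and $w_l\rightharpoonup\delta_1\xi$. Lower semicontinuity of $A$ and Lemma 9(c) give $\limsup_lA(w_l)\le\delta_2r$. Therefore
$$
\limsup_lW(w_l)\le L\Psi(\delta_2r,\delta_1\xi)<\delta_3r.
$$
So $\|w_l\|\le W(w_l)\le\delta_3r$ for large $l$. For such $l$, Lemma 9(a), with $v=-(\delta_2-\delta_1)x_l$, $\beta=\delta_2$ and $\theta=\delta_3$, gives
$$
\lim_n\lim_mA(x_{lnm}(\delta))\le\delta_3r.
$$
Also $x_{lnm}(\delta)=\delta_3(x_m-(1-\sigma)x')$, where $x'\in C_l$ and $\sigma=\delta_1/\delta_3\in(0,\sigma_0]$. By Lemma 9(b), $B(x_{lnm}(\delta))<\delta_3r$ for large $l$. Now apply Lemma 3(a). ∎

### 5.2. Propagation along the segment from $\xi$ to $0$

**Proposition 11.** *Let $\widetilde T:C\to X$ be $N$-nonexpansive. Suppose that $\xi$ lies in the coordinatewise closure of $\widetilde T(C_n)$ for every $n$. Then there is $t\in(0,1)$ such that $t\xi$ lies in the coordinatewise closure of $\widetilde T(tC_n)$ for every $n$.*

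*Proof.* Choose $x_n\in C_n$ with $\widetilde Tx_n\rightharpoonup\xi$. Let
$$
\Delta=\{\tau\in\mathbb R^3:1\ge\tau_1\ge\tau_2\ge\tau_3\ge0\},\qquad\mathbf 1=(1,1,1).
$$
For $\tau\in\Delta$ we have $x_{lnm}(\tau)\in\tau_1C_l\subset C$, because $0\in C$. Define elements of $Y$ by
$$
U_{ln}(\tau)=\lim_m\widetilde Tx_{lnm}(\tau),\qquad U_l(\tau)=\lim_nU_{ln}(\tau),\qquad U(\tau)=\lim_lU_l(\tau).
$$
These maps are Lipschitz in $\tau$ with a common constant, and $U_{ln}(\mathbf 1)=\xi$.

We use the following consequence of (2) and the lower semicontinuity of $A$ repeatedly. If $u$ is an iterated coordinatewise limit of a bounded family in $X$, then $e(u)$ is at most the corresponding limit of the $p$-norms, and hence of the $N$-norms.

*Step 1: upper bounds on the oscillation.* For $\tau\in\Delta$ and every $l$,
$$
\lim_ne(U_{ln}(\tau))\le\tau_3r,\qquad\lim_le(U_l(\tau))\le\tau_2r,\qquad e(U(\tau))\le\tau_1r.\tag{18}
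$$
To prove these, compare $x_{lnm}(\tau)$ with the points
$$
\tau_1x_l+\tau_2(x_n-x_l),\qquad\tau_1x_l,\qquad\tau_1x_k\quad(k\le l),
$$
respectively. The differences lie in $\tau_3(C_n-C_n)$, $\tau_2(C_l-C_l)$ and $\tau_1(C_k-C_k)$. Each comparison point stays fixed in the limit defining $U_{ln}$, $U_l$ or $U$, respectively. Its image under $\widetilde T$ lies in $X=\ker e$. Thus (18) follows from nonexpansiveness and Lemma 9(c) with $\beta=0$, letting $k\to\infty$ in the last case.

*Step 2: an inequality for $W$.* Let $\varepsilon,\delta\in\mathcal D$ with $\varepsilon_3+\delta_3\le1$. Put $\tau=\mathbf 1-\varepsilon$ and $\tau'=\tau-\delta$. Both points lie in $\Delta$. We claim that
$$
\lim_lW\big(U_l(\tau)-U_l(\tau')\big)\le\delta_3r.\tag{19}
$$
By the common Lipschitz bound, we may assume that $\varepsilon,\delta\in\operatorname{int}\mathcal D$. Fix $l$ large enough for Lemma 10 to apply to both. Then
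$$
\lim_ne(\xi-U_{ln}(\tau))\le\lim_n\lim_mN(x_{lnm}(\varepsilon))\le\varepsilon_3r,
$$
so $\lim_ne(U_{ln}(\tau))\ge\tau_3r$. Together with (18) for $\tau'$, this gives
$$
q:=\lim_n\lim_mp\big(\widetilde Tx_{lnm}(\tau)-\widetilde Tx_{lnm}(\tau')\big)\ge\lim_ne\big(U_{ln}(\tau)-U_{ln}(\tau')\big)\ge\delta_3r.
$$
On the other hand, continuity of $\Phi$, nonexpansiveness and Lemma 10 give
$$
\Phi\big(q,U_l(\tau)-U_l(\tau')\big)=\lim_n\lim_mN\big(\widetilde Tx_{lnm}(\tau)-\widetilde Tx_{lnm}(\tau')\big)\le\delta_3r.
$$
By (4), $q=\delta_3r$ and $W(U_l(\tau)-U_l(\tau'))\le\delta_3r$. This proves (19).

*Step 3: an inequality for $\Psi$.* Call $\tau\in\Delta$ *pinned* if $\mathbf 1-\tau\in\mathcal D$ and $U(1,1,\tau_3)=\xi$. We claim that if $\tau$ is pinned, $\delta\in\mathcal D$ and $\delta_3\le\tau_3$, then
$$
L\,\Psi\big(\delta_2r,\ U(\tau)-U(\tau-\delta)\big)\le\delta_3r.\tag{20}
$$
Put $\varepsilon=\mathbf 1-\tau$. The vector $U_l(1,1,\tau_3)$ does not depend on $l$, so it equals $\xi$. Moreover,
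$$
x_{lnm}(1,1,\tau_3)-x_{lnm}(\tau)=\varepsilon_2x_n-(\varepsilon_2-\varepsilon_1)x_l.
$$
Lemma 9(c) gives $\lim_le(\xi-U_l(\tau))\le\varepsilon_2r$, and hence $\lim_le(U_l(\tau))\ge\tau_2r$. By (2) and (18),
$$
\lim_lA\big(U_l(\tau)-U_l(\tau-\delta)\big)\ge\delta_2r.
$$
Now (20) follows from (19), the definition of $W$, and the continuity and monotonicity of $\Psi$.

*Step 4: a square of pinned points.* Let $\lambda=1/L$ and $\nu=(0,\lambda,1)\in\mathcal D$. By (20) and Lemma 1(a),
$$
U(\tau-\theta\nu)=U(\tau)\qquad\text{if $\tau$ is pinned and }0\le\theta\le\tau_3.\tag{21}
$$
For $0\le c\le1$ we have $U(1,c,0)=U(1,1,c)$, since both equal $\lim_n\lim_m\widetilde T((1-c)x_n+cx_m)$.

If $U(1,1,c)=\xi$, then $(1,1,c)$ is pinned, and (21) with $\theta=c$ gives
$$
U(1,1,1-\lambda c)=U(1,1-\lambda c,0)=\xi.
$$
Starting from $c=1$ and applying this twice, we obtain
$$
U(1,1,1-\lambda)=U(1,1,1-\lambda+\lambda^2)=\xi.
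$$
Apply (21) at the second of these points, with $\theta=\lambda^2$. This gives $U(1,1-\lambda^3,1-\lambda)=\xi$.

Put
$$
\tau(a,b)=(1-a,\ 1-\lambda^3+b,\ 1-\lambda).
$$
Since $\sigma_0\lambda^3>0$ and $L\lambda^3<\lambda$, there is $\sigma\in(0,1)$ such that
$$
\mathbf 1-\tau(a,b)=(a,\lambda^3-b,\lambda)\in\mathcal D\qquad(0\le a,b\le\sigma).
$$
All these points $\tau(a,b)$ are pinned, and $U(\tau(0,0))=\xi$.

*Step 5: a zigzag across the square.* For $h>0$, define $\beta=\beta(h)\ge0$ by
$$
\Psi(r,h\xi)=r(1+h\beta).
$$
By Lemma 1(b), $\beta(h)\to0$ as $h\downarrow0$. Fix $h\le\sigma_0$ small enough that $\beta\le1$. For an integer $J$, put
$$
\theta=\frac{\sigma}{Jh},\qquad\delta=\theta\,\big(h,\ 1,\ L(1+h\beta)\big),\qquad\tau^j=\tau\Big(\frac{j\sigma}J,\frac{j\sigma\beta}J\Big)\quad(0\le j\le J).
$$
Then $\delta\in\mathcal D$, and each $\tau^j$ is pinned. Take $J$ so large that $\delta_3\le1-\lambda$. Direct calculation shows that
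$$
\tau^j-\delta=\tau^{j+1}-\delta_3\nu.
$$
By (21), $U(\tau^j-\delta)=U(\tau^{j+1})$. So (20) gives
$$
\Psi\big(\theta r,\ U(\tau^j)-U(\tau^{j+1})\big)\le\theta\,\Psi(r,h\xi).
$$
Sum over $0\le j<J$, and use the subadditivity and homogeneity of $\Psi$. We obtain
$$
\Psi(r,hw_h)\le\Psi(r,h\xi),\qquad\text{where }w_h=\frac{\xi-U(\tau(\sigma,\sigma\beta(h)))}{\sigma}.
$$
As $h\downarrow0$, the vectors $w_h$ converge in norm to $(\xi-U(\tau(\sigma,0)))/\sigma$. Lemma 1(c) therefore yields
$$
U(\tau(\sigma,0))=(1-\mu\sigma)\xi\qquad\text{for some }|\mu|\le1.
$$
The last inequality in (18) gives $|1-\mu\sigma|\,r\le(1-\sigma)r$. Since $r>0$, this forces $\mu=1$.

Put $t=1-\sigma$. Then $t\xi=U(\tau(\sigma,0))$ is an iterated limit of points of $\widetilde T(tC_l)$. The sets $C_l$ decrease, so the proposition follows. ∎

### 5.3. End of the proof

Let $I$ be the set of $t\in[0,1]$ such that $t\xi$ lies in the coordinatewise closure of $T(tC_n)$ for every $n$. We have $1\in I$, since $Ty_n\rightharpoonup\xi$. The set $I$ is closed, since $T$ is Lipschitz and $C$ is bounded.

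If $t\in I$ and $t>0$, apply Proposition 11 to the $N$-nonexpansive map $\widetilde Tx=t^{-1}T(tx)$. It produces an element of $I$ smaller than $t$. Hence $\min I=0$, which means that $T0=0$.

Thus $T$ has a fixed point in both cases, $r=0$ and $r>0$. Therefore $(X,N)$ has the FPP, and the theorem is proved. ∎
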